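\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\so{{\mathbb S}^1}
\def\O{\Omega}
\def\ve{\varepsilon}
\def\va{\varphi}
\def\im{\imath}
\def\na{\nabla}
\def\p{\partial}
\def\cW{{\mathcal W}}
\def\cB{{\mathcal B}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\sgn{\operatorname{sgn}}

\title{Compactness and loss of compactness for critical points of Ginzburg-Landau type energies in simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a strictly star-shaped planar domain, the critical points of $\int_\O[(1/2)|\na u|^2+W(u)/\ve^2]$ with a fixed boundary datum subconverge, as $\ve\to0$, to a harmonic map with finitely many singularities. We prove that this fails in general simply connected domains, already for the Ginzburg-Landau potential. We construct a smooth simply connected domain in which, for every boundary datum, there are solutions with unbounded potential energy and no a.e.\ convergent subsequence. On the positive side, convergence holds for all loop-well potentials in every domain that carries an expanding holomorphic vector field.
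\end{abstract}

\section{Statement of the problem}

Let $\O$ be a bounded simply connected domain of $\R^2\simeq\C$ with smooth boundary. Let $W:\R^2\to[0,\infty)$ be a \emph{loop-well potential}. By this we mean that $W$ is smooth, its zero set is a smooth simple closed curve $\Gamma$ of length $2\pi$, $W\ge c\dist^2(\cdot,\Gamma)$ near $\Gamma$ for some $c>0$, and $\p W/\p r\ge0$ outside some disc. Given a smooth $g:\p\O\to\Gamma$ of degree $d$, the critical points of
\[
E_\ve(u)=\int_\O\left[\frac12|\na u|^2+\frac{W(u)}{\ve^2}\right]
\]
are the solutions of
\begin{equation}\label{EL}
\Delta u_\ve=\frac1{\ve^2}\na W(u_\ve)\ \text{ in }\O,\qquad u_\ve=g\ \text{ on }\p\O .
\end{equation}
The model is the Ginzburg-Landau (GL) potential $W(u)=(1-|u|^2)^2/4$.

When $\O$ is strictly star-shaped, every sequence of solutions with $\ve\to0$ has a subsequence such that
\begin{equation}\label{conv}
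u_{\ve_n}\to\gamma\Big(e^{\im\eta}\prod_{j=1}^N\Big(\frac{z-a_j}{|z-a_j|}\Big)^{D_j}\Big)
\quad\text{in }C^{1,\alpha}_{\rm loc}(\overline\O\setminus\{a_1,\dots,a_N\}),\ \forall\,\alpha<1 .
\end{equation}
Here $\gamma:\so\to\Gamma$ is an arc length parametrization, $a_j\in\O$, the $D_j$ are nonzero integers of sum $d$, and $\eta$ is harmonic. This is due to Bethuel, Brezis and H\'elein \cite[Chapter X]{bbh} in the GL case, and to Mironescu and Shafrir \cite[Theorem 1.1]{ms} in general. Whether it suffices that $\O$ be simply connected is recorded in \cite{ms} as an open problem, even in the GL case. Our main result gives a negative answer.

\begin{theorem}\label{main}
Let $W$ be the GL potential. There is a smooth bounded simply connected domain $\O$ such that, for every smooth $g:\p\O\to\so$, problem \eqref{EL} has solutions $\{u_\ve\}_{0<\ve<\ve_0}$ with the following properties as $\ve\to0$.
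\begin{enumerate}
\item $\ve^{-2}\int_\O W(u_\ve)\to\infty$ and $E_\ve(u_\ve)/|\log\ve|\to\infty$.
\item $|u_\ve|\to1$ strongly and $u_\ve\rightharpoonup0$ weakly in $L^2(\O)$. In particular, no subsequence converges a.e.
\end{enumerate}
Given a smooth bounded simply connected domain $\O_0$ and a disc $B$ centered on $\p\O_0$, one can choose $\O$ so that $\O\setminus B=\O_0\setminus B$.
\end{theorem}

A geometric hypothesis is therefore indispensable, even when $g\equiv1$. It can, however, be much weaker than star-shapedness.

\begin{theorem}\label{pos}
Assume that there is $X\in C^1(\overline\O;\C)$, holomorphic in $\O$, such that
\begin{equation}\label{field}
\Re X'>0\ \text{ in }\overline\O,\qquad X\cdot n\ge0\ \text{ on }\p\O,
\end{equation}
where $n$ is the outward normal. Then, for every loop-well potential and every smooth $g$, each sequence of solutions with $\ve\to0$ has a subsequence satisfying \eqref{conv}.
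\end{theorem}

Condition \eqref{field} holds in star-shaped and in spirallike domains, with $X=e^{\im\alpha}z$, $|\alpha|<\pi/2$. It also holds in thin neighborhoods of any simple analytic arc, however much the arc winds. Indeed, let $F$ be the holomorphic extension of an arc length parametrization, let $\O$ be the image of a thin ellipse centered at $0$, and define $X\circ F=zF'$. Then $X'\circ F=1+zF''/F'$ has real part $1$ on the real axis. We do not know whether a condition like \eqref{field} is necessary for compactness.

Theorem \ref{pos} needs only a variant of the Pohozaev identity together with the analysis of \cite{ms}. The proof of Theorem \ref{main} has three ingredients.
\begin{enumerate}
\item \emph{A domain with a vortex equilibrium for $g\equiv1$.} Such an equilibrium persists when all the degrees are multiplied by a large factor. We obtain it by adding a small bump to the Koebe slit, which produces a gain of first order at a cost of second order. Carleson and Makarov \cite{cm} exploit perturbations of a slit in a similar spirit, for Brennan's problem.
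\item \emph{Nested clusters.} Solutions are known to exist near nondegenerate equilibria with degrees $\pm1$ \cite{lin,pr,dkm}. For large degrees this method requires the nondegeneracy of the radial vortex, and the complete proofs known to us cover only the degrees up to $3$; see \cite{dlmwy} and the discussion there. We replace instead each vortex of large degree by a hierarchy of clusters of vortices of degree $\pm1$. The clusters are built on the roots of the Adler-Moser polynomials \cite{am}, whose link with vortex equilibria is classical; see \cite{bar,lw}.
\item \emph{The force that fixes the size of a cluster.} Ovchinnikov and Sigal \cite{os} proposed to use the correction of order $R^{-2}$ to the energy of a cluster of size $R\ve$. Esposito \cite{esp} and Kurzke \cite{kur} showed that it vanishes. We compute the next term, which is of order $R^{-4}\log R$ and does not vanish. A related strict estimate, for symmetric solutions on cones, is used by Chen, Liu, Wei and Yang \cite{clwy} to find a nonradial entire solution.
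\end{enumerate}

Section \ref{s2} fixes the notation and contains the proof of Theorem \ref{pos}. The domain is constructed in Section \ref{s3} and the clusters in Section \ref{s4}; both sections deal with point vortices only. In Section \ref{s5} we pass to solutions of \eqref{EL} and prove Theorem \ref{main}.

\section{Preliminaries}\label{s2}

\subsection{A Pohozaev identity}

\begin{proof}[Proof of Theorem \ref{pos}]
If $\phi$ maps $\O$ conformally onto the unit disc, the field $\phi/\phi'$ points strictly outward on $\p\O$. Adding a small multiple of it to $X$, we may assume that $X\cdot n>0$. Multiply \eqref{EL} by $X\cdot\na u_\ve$ and integrate. The interior terms involving $\na u_\ve$ cancel by the Cauchy-Riemann equations. With $\sigma$ the unit tangent, we get
\[
\frac2{\ve^2}\int_\O(\Re X')\,W(u_\ve)+\frac12\int_{\p\O}(X\cdot n)|\p_nu_\ve|^2
=\int_{\p\O}\Big[\frac12(X\cdot n)|\p_\sigma g|^2-(X\cdot\sigma)\,\p_nu_\ve\cdot\p_\sigma g\Big].
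\]
Hence $\ve^{-2}\int_\O W(u_\ve)+\int_{\p\O}|\p_nu_\ve|^2\le C$. This is the conclusion of \cite[Lemma 5.1]{ms}. The rest of \cite[Section 5]{ms} derives \eqref{conv} from this bound, with no further use of star-shapedness.
\end{proof}

From now on $W$ is the GL potential, and $(u,v)=\Re(\bar uv)$.

\subsection{Vortex equilibria}

Consider distinct points $a_j\in\O$ with real weights $d_j\ne0$ such that $\sum d_j=d$. Let $H$ be the meromorphic function with simple poles of residue $d_j$ at the $a_j$ and such that $\Im(H\,dz)=d\arg g$ along $\p\O$. Explicitly, let $F$ map the unit disc conformally onto $\O$, let $a_j=F(\zeta_j)$, and write $g\circ F=\zeta^de^{\im\Im\mathfrak h}$ on the circle, with $\mathfrak h$ holomorphic. Then $H$ is the logarithmic derivative of $\Psi$, where
\[
\Psi\circ F=e^{\mathfrak h}\prod_j\big[(\zeta-\zeta_j)(1-\bar\zeta_j\zeta)\big]^{d_j}.
\]
For integer weights, $u_*=\Psi/|\Psi|=e^{\im\va}$ is the canonical harmonic map of \cite{bbh}, and $|\na\va|=|H|$. We define $h_j,\lambda_j,\kappa_j$ by
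\begin{equation}\label{coef}
\frac{H(z)}{d_j}=\frac1{z-a_j}+h_j+\lambda_j(z-a_j)+3\kappa_j(z-a_j)^2+\cdots .
\end{equation}

The renormalized energy \cite[Chapter I]{bbh} is the limit of $\frac12\int_{\O\setminus\bigcup B(a_j,t)}|H|^2+\pi\sum d_j^2\log t$ as $t\to0$. By Green's formula it equals
\begin{equation}\label{ren}
\cW(a)=-\pi\sum_{j\ne l}d_jd_l\log|a_j-a_l|+\sum_{j,l}d_jd_l\,S(a_j,a_l)-2\pi\sum_jd_j\Re\mathfrak h(\zeta_j)+\text{const},
\end{equation}
where
\[
S(F(\zeta),F(\zeta'))=-\pi\log\Big|(1-\zeta\bar\zeta')\frac{\zeta-\zeta'}{F(\zeta)-F(\zeta')}\Big|
\]
is smooth, symmetric, and harmonic in each variable. It follows that $\p\cW/\p a_j=-\pi d_j^2h_j$. The configuration is an \emph{equilibrium} if all the $h_j$ vanish. A solution of a system of equations, and in particular an equilibrium, is \emph{nondegenerate} if the real Jacobian matrix of the system is invertible there.

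\subsection{The vortex of degree one}

Let $V_0=f(r)e^{\im\theta}$ be the radial entire solution, so that
\begin{equation}\label{ode}
f''+\frac{f'}s=\frac f{s^2}-(1-f^2)f,\qquad f(0)=0,\quad f(\infty)=1,\quad f>0\text{ on }(0,\infty).
\end{equation}
Near $0$, $f(s)/s$ is a smooth function of $s^2$. At infinity $1-f^2=s^{-2}+O(s^{-4})$, and this expansion may be differentiated \cite{hh,pr}. Also, $\int_{\R^2}(1-f^2)^2=2\pi$ \cite{bmr}.

Set $L_0v=-\Delta v-(1-f^2)v+2(V_0,v)V_0$. We use the following theorem of del Pino, Felmer and Kowalczyk \cite{dfk}: on the space of maps such that
\begin{equation}\label{space}
\int_{\R^2}\big[|\na v|^2+(1-f^2)|v|^2+(V_0,v)^2\big]<\infty,
\end{equation}
the quadratic form of $L_0$ is nonnegative, and it vanishes only on the real span of $\p_1V_0$ and $\p_2V_0$. By a cutoff argument, every solution of $L_0v=0$ satisfying \eqref{space} lies in this span.

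\section{An equilibrium for a constant boundary condition}\label{s3}

Let $\mathcal D=\{(2/3)^m;\ m=0,1,2,\dots\}$. This section is devoted to the following statement.

\begin{proposition}\label{seed}
There is a smooth bounded simply connected domain $\O$ which carries, for $g\equiv1$, a nondegenerate equilibrium of eight points such that $|d_j|\in\mathcal D$ and $\kappa_j\ne0$ for all $j$, and such that $H$ has a simple zero in $\O$. For $\O_0$ and $B$ as in Theorem \ref{main}, one can have $\O\setminus B=\O_0\setminus B$.
\end{proposition}

Here it is convenient to let $F$ map the upper half-plane $\HH$ onto the domain. For $g\equiv1$ and $a_j=F(\zeta_j)$ we have
\begin{equation}\label{Hhalf}
H(F(\zeta))F'(\zeta)=\sum_ld_l\Big(\frac1{\zeta-\zeta_l}+\frac1{\zeta-\bar\zeta_l}\Big),
\end{equation}
and the equations $h_j=0$ become
\begin{equation}\label{eq}
\frac{d_j}2\,\frac{F''}{F'}(\zeta_j)=\frac{d_j}{\zeta_j-\bar\zeta_j}+\sum_{l\ne j}d_l\Big(\frac1{\zeta_j-\zeta_l}+\frac1{\zeta_j-\bar\zeta_l}\Big).
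\end{equation}
We first drop the condition $\sum d_j=0$ and take \eqref{Hhalf} as the definition of $H$. This amounts to placing a compensating charge at the boundary point $F(\infty)$.

The bump is given by
\[
\phi(\omega)=\omega-\frac14\Big(\frac1{\omega+\im-\sqrt3}+\frac1{\omega+\im+\sqrt3}\Big).
\]
On $\overline\HH$ we have $\Im\phi>0$ and $|\phi'-1|\le1/2$, so $\phi$ is injective there. Since $3\im+\sqrt3=2\sqrt3e^{\im\pi/3}$ and $3\im-\sqrt3=2\sqrt3e^{2\im\pi/3}$, we have
\begin{equation}\label{crit}
\phi''(2\im)=0,\qquad\phi'''(2\im)\ne0 .
\end{equation}

\begin{lemma}\label{anchor}
There are $e,e'\in\mathcal D$ such that, with $(e_1,e_2,e_3)=(e,-e,-e')$, the system
\begin{equation}\label{eqa}
\frac{e_j}2\,\frac{\phi''}{\phi'}(\omega_j)=1+\frac{e_j}{\omega_j-\bar\omega_j}+\sum_{l\ne j}e_l\Big(\frac1{\omega_j-\omega_l}+\frac1{\omega_j-\bar\omega_l}\Big),\qquad j=1,2,3,
\end{equation}
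has a nondegenerate solution in $\HH$. For this solution, the function $T(\omega)=1+\sum_le_l\big[(\omega-\omega_l)^{-1}+(\omega-\bar\omega_l)^{-1}\big]$ has a simple zero in $\HH$.
\end{lemma}

\begin{proof}
Take first $e'=0$ and write $\omega_1=c+ey$, $\omega_2=c-ey$. The first equation, and the difference of the first two divided by $e$, read
\[
1-\frac1{2y}=O(e),\qquad\frac{\phi''}{\phi'}(c)=O(e),
\]
with smooth remainders. By \eqref{crit} and the implicit function theorem, for small $e$ they have a nondegenerate solution with $(c,y)$ close to $(2\im,1/2)$. As $e\to0$,
\[
T(c+ez)\to1+\frac1{z-1/2}-\frac1{z+1/2}=\frac{z^2+3/4}{z^2-1/4}.
\]
Fix $e\in\mathcal D$ so small that $T$ has two simple zeros near $c$. For $e'=0$ the third equation is $T(\omega_3)=0$, and we take for $\omega_3$ one of these zeros. The Jacobian of \eqref{eqa} is then block triangular and invertible. The solution, and the other zero of $T$, persist for small $e'\in\mathcal D$.
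\end{proof}

\begin{lemma}\label{leaf}
There are a conformal map $F$ of $\HH$ onto a smooth bounded domain and a nondegenerate solution of \eqref{eq} with four points, such that $|d_j|\in\mathcal D$, $\kappa_j\ne0$, and $H$ has a simple zero.
\end{lemma}

\begin{proof}
Let $K(z)=z/(1-z)^2$ be the Koebe function. For $\vartheta\in\C$ close to $1$ and small $r>0$, set
\[
K_\vartheta(\zeta)=K\Big(\vartheta\,\frac{\zeta-\im}{\zeta+\im}\Big),\qquad
\phi_r(\zeta)=1+r\phi\Big(\frac{\zeta-1}r\Big),\qquad F=K_\vartheta\circ\phi_r .
\]
We have $K_\vartheta''/K_\vartheta'(\im)=\im-2\im\vartheta$, and $K_\vartheta''/K_\vartheta'$ is holomorphic near $(\zeta,\vartheta)=(1,1)$. Near $\im$ we have $\phi_r(\zeta)=\zeta+O(r^2)$.

Take $\zeta_0=\im$, $d_0=1$, and $\zeta_j=1+r\omega_j$, $d_j=re_j$ for $j=1,2,3$. Since $(1-\im)^{-1}+(1+\im)^{-1}=1$, the equations \eqref{eq} with $j\ge1$ coincide with \eqref{eqa} up to smooth terms of order $r$. As $e_1+e_2+e_3=-e'$, the equation with $j=0$ is
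\[
\im-2\im\vartheta=-\im-\frac{4re'}{\im-1}+O(r^2).
\]
For small $r$ the implicit function theorem gives a solution $(\omega_1,\omega_2,\omega_3,\vartheta)$, with
\[
\vartheta=1-(1-\im)e'r+O(r^2).
\]
The essential point is that $|\vartheta|<1$. Thus $K_\vartheta$ is holomorphic and injective near $\overline\HH\cup\{\infty\}$, and $F$ maps $\HH$ conformally onto a smooth bounded domain. Fix a small $r\in\mathcal D$. The simple zero of $T$ gives a simple zero of $H$.

It remains to perturb $F$. Replace it by $F+sP\circ F$, where $s$ is real and small and $P$ is a polynomial vanishing to order exactly three at each $a_j$. The points $\zeta_j$ still solve \eqref{eq}, and the Jacobian changes by $s$ times an invertible matrix. Hence the solution is nondegenerate for small $s\ne0$. Repeat the operation with a polynomial vanishing to order exactly four. This leaves the Jacobian unchanged and adds $-sP^{(4)}(a_j)/24$ to $\kappa_j$. Neither operation changes the right-hand side of \eqref{Hhalf}.
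\end{proof}

\begin{proof}[Proof of Proposition \ref{seed}]
Let $\O_1=F(\HH)$ and $P_1=F(\infty)$, with $F$ as in Lemma \ref{leaf}. Let $(\O_2,P_2)$ be a translate of $(\O_1,P_1)$ at positive distance from it. Join $P_1$ to $P_2$ by a channel of width $\eta$ along a fixed exterior arc, and round the corners. This gives a smooth simply connected domain $\O^\eta\supset\O_1\cup\O_2$. Put in $\O_1$ four points close to those of Lemma \ref{leaf}, with weights $d_j$. Put in $\O_2$ four points close to their translates, with weights $-d_j$. The total weight is zero.

Let $F_\eta:\HH\to\O^\eta$ be conformal, with $F_\eta(\im)=F(\im)$ and $F_\eta'(\im)/F'(\im)>0$. By Carath\'eodory's kernel theorem \cite[Chapter 1]{pom}, $F_\eta\to F$ locally uniformly as $\eta\to0$.

Moreover, $F_\eta^{-1}\to\infty$ uniformly on $\O_2$. To see this, fix a small $t$ and let $\eta\ll t^2$. By the length-area inequality \cite[Chapter 2]{pom}, one of the crosscuts $\O_1\cap\p B(P_1,s)$, $t^2<s<t$, is mapped by $F_\eta^{-1}$ to an arc of spherical length at most $C|\log t|^{-1/2}$. For small $\eta$ this arc passes close to $\infty$, because $F_\eta^{-1}\to F^{-1}$ at the midpoints of the crosscuts. It also separates $F_\eta^{-1}(\O_2)$ from $\im$, and the assertion follows.

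Consequently, the points of $\O_2$ contribute $o(1)$ to \eqref{Hhalf}, locally uniformly in $\HH$. The convergence holds in $C^1$ with respect to the positions, by Cauchy's estimates. The same is true with $\O_1$ and $\O_2$ exchanged. The eight equations $h_j=0$ thus converge in $C^1$ to two decoupled copies of the nondegenerate system of Lemma \ref{leaf}. For small $\eta$ we obtain an equilibrium with all the required properties.

Finally, place a small similar copy of this domain in $B\setminus\overline{\O_0}$, and join it to $\O_0$ by a thin channel inside $B$. By the kernel theorem again, the equilibrium and its properties persist.
\end{proof}

\section{Nested clusters}\label{s4}

\subsection{Two model clusters}

For $k=2,3$ let $\psi=P/Q$, where
\[
P=z^3-1,\ Q=z\quad(k=2),\qquad\qquad P=z^6-5z^3+tz-5,\ Q=z^3-1\quad(k=3).
\]
The parameter $t\in\C$ is small, and is absent if $k=2$. The function $\psi$ has $k^2$ simple zeros and poles $\omega_\nu(t)$. We give the weight $e_\nu=1$ to the zeros and $e_\nu=-1$ to the poles, and define $h_\nu,\lambda_\nu,\kappa_\nu(t)$ by \eqref{coef} with $H=\psi'/\psi$. Since $(\sum e_\nu)^2=k^2=\sum e_\nu^2$, the function
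\[
\mathcal L(\omega)=\sum_{\nu\ne\nu'}e_\nu e_{\nu'}\log|\omega_\nu-\omega_{\nu'}|
\]
is invariant under similarities.

\begin{lemma}\label{model}
\begin{enumerate}
\item $\sum e_\nu\omega_\nu=\sum e_\nu\omega_\nu^2=0$ and $\sum e_\nu\omega_\nu^3=m_k$, where $m_2=3$ and $m_3=12$.
\item $\omega(t)$ is a critical point of $\mathcal L$. The kernel of the Hessian at $\omega(0)$ has the complex basis formed by $(1,\dots,1)$, $\omega(0)$ and, if $k=3$, $\omega'(0)$.
\item $\kappa_\nu(0)\ne0$ for all $\nu$. If $k=2$, then $\sum|\lambda_\nu|^2=4/3$.
\item If $k=3$, the points form three triples $\{\nu_0,\nu_1,\nu_2\}$ with $\kappa_{\nu_m}(t)=\kappa_{\nu_0}(e^{2\pi\im m/3}t)$. For the triple of poles, $\kappa_{\nu_0}'(0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from the expansions $\psi=z^2(1-z^{-3})$ and $\psi=z^3(1-4z^{-3}+O(z^{-5}))$ at infinity.

Set $[P,Q]=P''Q-2P'Q'+PQ''$. For any polynomials such that $PQ$ has simple roots,
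\[
\frac{[P,Q]}{PQ}=H^2+(\log PQ)''=\sum_\nu\frac{2h_\nu}{z-\omega_\nu}.
\]
Using $[z^a,z^b]=((a-b)^2-a-b)z^{a+b-2}$, one checks that $[P,Q]=0$ in both cases. The kernel of the Hessian corresponds to the pairs $\dot P=\sum\alpha_mz^m$, $\dot Q=\sum\beta_mz^m$, of lower degrees than $P$, $Q$, such that $[\dot P,Q]+[P,\dot Q]=0$. For $k=2$ this equation means $\alpha_2=3\beta_0$, $\alpha_1=0$. For $k=3$ and $t=0$ it means
\[
\alpha_5=2\beta_2,\quad\alpha_2=-5\beta_2,\quad\alpha_4=\beta_1=0,\quad\alpha_3=5\beta_0,\quad\alpha_0=10\beta_0 .
\]
So the kernel has dimension $k$. It contains the vectors of item 2, and these are independent by item 1.

Let $k=2$. At the origin, $\lambda=0$ and $\kappa=1$. At $z=1$ we have $\log(\psi(1+y)/3y)=y^2/3-y^3/3+\cdots$, so $|\lambda|=2/3$ and $\kappa=-1/3$ at the three zeros.

Let $k=3$. At a zero of $\psi$ we have $12\kappa=(\psi''/\psi)'$, and $\psi''/\psi=-2(\log Q)''$. Hence $\kappa=-(z^6+7z^3+1)/(z^3-1)^3$ there. This does not vanish when $z^6=5z^3+5$. At the pole $z=1$, the expansion $P(1+y)=(t-9)(1+y)+15y^3+\cdots$ gives $\kappa=-\frac13-\frac{15}{t-9}$. The symmetry in item 4 holds because $\psi$ depends only on $z^3$ and $tz$.
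\end{proof}

We fix a complex complement $Y_k$ of the span of $\omega(0)$ and $\omega'(0)$ in the space $\{\sum e_\nu\omega_\nu=0\}$. For small $t$, the Hessian of $\mathcal L$ at $\omega(t)$ is nondegenerate on $Y_k$.

\subsection{The renormalized energy of a hierarchy}

Let now $\O$ be any smooth bounded simply connected domain, let $g$ be smooth, and let $J\ge1$. An equilibrium $(a_m,D_m)$ is called \emph{$J$-admissible} if it is nondegenerate and, for each $m$, either $|D_m|=1$, or
\[
|D_m|=k_{m,1}\cdots k_{m,J}\quad\text{with }k_{m,l}\in\{2,3\},\ k_{m,J}=2,\qquad\text{and}\quad\kappa_m\ne0 .
\]

We attach a forest to such an equilibrium. Its roots are the indices $m$, and have level $1$. Roots with $|D_m|=1$ have no children. In the other trees, a vertex $\mu$ of level $l\le J$ and weight $D_\mu$ has $k_\mu^2$ children $\nu$, where $k_\mu=k_{m,l}$. They are indexed by the points of the corresponding model and have weights $D_\nu=e_\nu D_\mu/k_\mu$. Vertices with children are \emph{inner}, the others \emph{terminal}. There are $N=\sum D_m^2$ terminal vertices $j$, with weights $d_j=\pm1$. We denote by $\mu^-$ the parent of $\mu$.

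For small $\delta>0$, we define the position of a root $m$, and that of a child $\nu$ of a vertex $\mu$ of level $l$, by
\begin{equation}\label{tree}
z_m=a_m+\delta^{3/2}x_m,\qquad z_\nu=z_\mu+s_\mu\big(\omega_\nu(t_\mu)+\delta^{3/2}y_{\mu,\nu}\big),\quad s_\mu=\delta^le^{\sigma_\mu}.
\end{equation}
The parameters are $p=(x_m,\sigma_\mu,t_\mu,y_\mu)$, with $x_m,\sigma_\mu\in\C$, $t_\mu$ small, and $y_\mu\in Y_{k_\mu}$. Let $z(p)\in\O^N$ be the configuration of the terminal vertices. Each $z_\mu$ is the barycenter of its weighted children. So, by the choice of $Y_k$, the map $p\mapsto z(p)$ is a local diffeomorphism for bounded $p$ and small $\delta$.

\begin{proposition}\label{hier}
There are a closed ball $\cB$, a smooth function $\mathcal F$ with a nondegenerate critical point at the center of $\cB$, and a constant $C_0$, such that the configuration $z(p)$ satisfies, in $C^1(\cB)$ as $\delta\to0$,
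\begin{gather}
\delta^{-3}\big(\cW(z(p))-C_0\big)-\frac{9\pi}2\,\delta^{4J}\sum_{j=1}^N|\lambda_j|^2\to\mathcal F,\label{lim}\\
\delta^Jh_j=O(\delta^{3/2}).\label{force}
\end{gather}
\end{proposition}

\begin{proof}
All the expansions below are Taylor expansions of smooth functions of $p$ and $\delta^{1/2}$, so they hold in $C^1$ on compact sets of parameters.

\emph{Step 1. The forces.} Fix a terminal vertex $j$, and group the other terminal vertices of its tree according to their last common ancestor with $j$. The models are equilibria. Hence an ancestor of level $J$ contributes $O(\delta^{3/2-J})$ to $h_j$, and one of level $l<J$ contributes $O(\delta^{1-l})$. The rest of $h_j$ is $O(\delta)$, because $(a_m,D_m)$ is an equilibrium. This proves \eqref{force}. Similarly, by item 3 of Lemma \ref{model},
\[
\delta^{4J}\sum_j|\lambda_j|^2\to\frac43\sum_{\mu\text{ inner, of level }J}e^{-4\Re\sigma_\mu}.
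\]

\emph{Step 2. The energy.} For an inner vertex $\mu$, let $M_q(\mu)=\sum d_j(z_j-z_\mu)^q$, the sum being over its terminal descendants. By item 1 of Lemma \ref{model} and downward induction on the level,
\[
M_0=D_\mu,\qquad M_1=0,\qquad M_2=O(\delta^{3/2})s_\mu^2,\qquad M_3=\big(D_\mu m_{k_\mu}/k_\mu+O(\delta^{3/2})\big)s_\mu^3 .
\]
In the first sum of \eqref{ren}, consider the pairs whose last common ancestor is $\mu$, and expand the logarithms around the positions of the children of $\mu$. These pairs contribute
\[
-\pi\frac{D_\mu^2}{k_\mu^2}\,\mathcal L\big(\omega(t_\mu)+\delta^{3/2}y_\mu\big)
-2\pi\sum_{\nu\text{ inner},\ \nu^-=\mu}\Re\frac{D_\nu\kappa_\nu(t_\mu)M_3(\nu)}{s_\mu^3}+O(\delta^{7/2}).
\]
Expand the remaining terms of \eqref{ren} around the roots. They give the renormalized energy of $(z_m,D_m)$, plus $-2\pi\sum_m\Re(D_m\kappa_mM_3(m))+O(\delta^{7/2})$. Therefore \eqref{lim} holds with
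\[
\mathcal F=\mathcal Q(x)+\sum_\mu\mathcal Q_\mu(t_\mu;y_\mu)-\sum_\mu A_\mu\Re\big(\kappa_\mu e^{3(\sigma_\mu-\sigma_{\mu^-})}\big)-6\pi\sum_{\mu\text{ of level }J}e^{-4\Re\sigma_\mu}.
\]
The sums run over inner vertices, and $A_\mu=2\pi D_\mu^2m_{k_\mu}/k_\mu$. The quadratic forms $\mathcal Q$ and $\mathcal Q_\mu(t_\mu;\cdot)$ are nondegenerate. For a root we set $\sigma_{\mu^-}=0$, and for the other vertices $\kappa_\mu$ stands for $\kappa_\mu(t_{\mu^-})$.

\emph{Step 3. The critical point.} No $\kappa_\mu$ vanishes, so we may replace the variables $\sigma_\mu$ by $\eta_\mu$, where $e^{3\eta_\mu}=A_\mu\kappa_\mu e^{3(\sigma_\mu-\sigma_{\mu^-})}$. For fixed $(\Re\eta,t)$, the function $\mathcal F$ has a nondegenerate critical point at $x=0$, $y=0$, $\Im\eta=0$. It thus suffices to find a nondegenerate critical point, with $\eta$ real, of
\[
\mathcal G(\eta,t)=\sum_\mu e^{3\eta_\mu}+6\pi\sum_{\mu\text{ of level }J}e^{\ell_\mu},\qquad
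\ell_\mu=\sum_{\nu\preceq\mu}\Big(\frac43\log|A_\nu\kappa_\nu|-4\eta_\nu\Big).
\]
Here $\nu\preceq\mu$ means that $\nu$ is $\mu$ or one of its ancestors.

The function $\mathcal G(\cdot,0)$ is strictly convex. It is also coercive: on a sublevel set, each $\eta_\mu$ is bounded above and the sum along each branch is bounded below. Let $\eta^0$ be its minimizer. By uniqueness, $\eta^0$ is invariant under the permutations of the three subtrees issued from any triple of Lemma \ref{model}. The sum of $\log|\kappa_\nu(t)|$ over a triple is harmonic and invariant under the rotation by $2\pi/3$, so its first and second derivatives vanish at $t=0$. Hence $(\eta^0,0)$ is a critical point of $\mathcal G$, and the second derivatives of the $\ell_\mu$ cancel in the Hessian. In the direction $(\dot\eta,\dot t)$, the Hessian is therefore
\[
9\sum_\mu e^{3\eta^0_\mu}\dot\eta_\mu^2+6\pi\sum_{\mu\text{ of level }J}e^{\ell_\mu}\dot\ell_\mu^2 .
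\]
If this vanishes, then $\dot\eta=0$ and all the $\dot\ell_\mu$ are zero. Suppose that $\dot t_\mu\ne0$ for some $\mu$, chosen of maximal level. Compare three branches passing through the three poles among the children of $\mu$. We find that the numbers $\Re\big(e^{2\pi\im m/3}\dot t_\mu\,\kappa_{\nu_0}'(0)/\kappa_{\nu_0}(0)\big)$, $m=0,1,2$, are equal. This contradicts $\kappa_{\nu_0}'(0)\ne0$. The Hessian is thus positive definite.
\end{proof}

\section{Solutions with many vortices}\label{s5}

Theorem \ref{main} will follow from Proposition \ref{seed} and the next result, which holds in every smooth bounded simply connected domain.

\begin{theorem}\label{real}
Let $(a_m,D_m)$ be a $J$-admissible equilibrium, with canonical harmonic map $u_*$, and let $N=\sum D_m^2$. For all small $\ve$, problem \eqref{EL} has a solution $u_\ve$ such that, as $\ve\to0$,
\[
u_\ve\to u_*\ \text{ in }L^2(\O),\qquad\frac1{\ve^2}\int_\O W(u_\ve)\to\frac\pi2N,\qquad E_\ve(u_\ve)=\pi N|\log\ve|+O(1).
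\]
\end{theorem}

\subsection{Scales and notation}

For small $\ve$, define a large $R$ and a small $\delta$ by
\begin{equation}\label{scales}
\delta^3=R^{-4}\log R,\qquad\ve=\delta^J/R .
\end{equation}
Then $R^{-C}\le\ve\le R^{-2}$. Constants may depend on the equilibrium, but not on $\ve$ or on $p\in\cB$.

We work in $G=\O/\ve$, where the energy is $E(u)=\int_G[\frac12|\na u|^2+\frac14(1-|u|^2)^2]$ and $E'(u)=-\Delta u-(1-|u|^2)u$. The vortices are at $b_j=z_j(p)/\ve$, at mutual distances at least $cR$. From now on $H,\va,h_j,\lambda_j$ refer to this configuration in $G$. Let $r(x)=\min_j|x-b_j|$. Near $b_j$ we write $z=x-b_j=re^{\im\theta}$. Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

We need estimates for derivatives in $p$, taken in a frame that moves with the vortices. Let $\dot p$ be a unit vector, and let $\dot z_\mu$, $\dot b_j$ be the corresponding derivatives. For a small fixed $c$, set
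\[
X(x)=\sum_\mu\chi\Big(\frac{|\ve x-z_\mu|}{c\,\delta^{\,\text{level}(\mu)-1}}\Big)\frac{\dot z_\mu-\dot z_{\mu^-}}\ve .
\]
The sum is over all vertices, with $\dot z_{\mu^-}=0$ for a root. Then $X=\dot b_j$ on $B(b_j,cR/2)$, $X=0$ near $\p G$, and $|D^kX|\le C_kr^{1-k}$ for $k\ge1$.

For a quantity $A$ depending on $x$ and $b$, put $\dot A=\p_bA\cdot\dot b+X\cdot\na A$. We write
\[
A=O^1(m)\quad\text{if}\quad|A|+|\dot A|\le Cm\ \text{ for all }p\in\cB\text{ and all unit vectors }\dot p.
\]
When $A$ does not depend on $x$, this is a bound in $C^1(\cB)$. Such bounds can be added and multiplied. Since $\div X$ is bounded, they can also be integrated over $G$.

The function $H-\sum d_j/(x-b_j)$ is $\ve$ times a smooth function of $(\ve x,\ve b)$, and $|X(x)-\dot b_j|\le C|x-b_j|$. Hence
\begin{equation}\label{Hb}
\na^kH=O^1(r^{-1-k}),\qquad|\dot\va|\le C .
\end{equation}
Likewise $H-d_j/z=O^1(1/R)$ on $B(b_j,cR/2)$, where $\dot z=0$.

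Set $\xi=1/H$. Fix $\varrho=c_1R$, with $c_1\le c/16$ so small that $|\xi'-d_j|\le1/4$ on $B(b_j,4\varrho)$ and $|H|<1/\varrho$ where $r\ge2\varrho$. By Cauchy's estimates, \eqref{force} and \eqref{scales}, we have on $B(b_j,4\varrho)$
\begin{equation}\label{loc}
d_jH=\frac1z+h_j+\lambda_jz+O^1\Big(\frac{r^2}{R^3}\Big),\qquad
\lambda_j=O^1(R^{-2}),\qquad h_j=O^1(\hbar),\quad\hbar:=R^{-3}\sqrt{\log R}.
\end{equation}

\subsection{An approximate solution}

Let $\rho=f(|\xi|)$. In the collar $\{\dist(x,\p G)<1\}$ we modify this definition by multiplying $1-\rho$ by $1-\chi(\dist(x,\p G))$, so that $\rho=1$ on $\p G$. Put $\chi_R(r)=\chi(r/\varrho)-\chi(r/2)$ and $T_j=\lambda_je^{2\im\theta}$. Define
\[
\alpha=\tfrac32d_j\,\chi_R(r)\Im T_j\ \text{ on }B(b_j,\varrho),\qquad\alpha=0\ \text{ elsewhere},
\]
and
\[
U=\rho e^{\im\va},\qquad V=\rho e^{\im(\va+\alpha)} .
\]
The map $V$ belongs to $C^2(\overline G)$ and takes the prescribed boundary values. It is smooth near $b_j$, because $f(|\xi|)/|\xi|$ and $|\xi|e^{\im\va}$ are. Up to a constant phase, $V(b_j+\cdot)$ converges in $C^2_{\rm loc}$ to $V_0$ or $\overline{V_0}$, at the rate $O(R^{-2})$. Moreover, $V$ and $\na V$ are $O^1(1)$, and $|\na V|+|1-\rho^2|\le C/(1+r)$.

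\begin{lemma}\label{res}
\begin{enumerate}
\item $E'(V)=O^1(m_1)$, with $\|m_1\|_2\le CR^{-2}$ and $\|m_1\|_1\le CR^{-2}\log R$.
\item $\rho^2\na(\va+\alpha)=K+Y$, where $\div K=0$, $Y=O^1(m_2)$ and $\|m_2\|_2\le CR^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside the collar, \eqref{ode} and the holomorphy of $\xi$ give, with $s=|\xi|$,
\[
e^{-\im\va}E'(U)=(1-|\xi'|^2)\Big(f''(s)+\frac{f'(s)}s\Big)+2\im\,\frac{f'(s)}s\Im\xi' .
\]
For $r\le2\varrho$ we have $\xi'=d_j+O^1(\hbar r+r^2R^{-2})$, so this is $O^1(R^{-2}(1+r)^{-2})$. The terms of $E'(V)$ that contain $\alpha$ obey the same bound. For $r\ge2\varrho$ we have $\rho=1-|H|^2/2+O(|H|^4)$, and \eqref{Hb} gives $E'(V)=O^1(r^{-4})$. In the collar, whose area is $O(1/\ve)$, we have $E'(V)=O^1(\ve^2)$. This proves item 1.

Define $K=\na\va$ outside the discs $B(b_j,\varrho)$, and inside them
\[
K=\na\va+d_j\,\chi(r/\varrho)\big(f(r)^2-1\big)\na\theta-\tfrac12d_j\na^\perp(\chi_R\Re T_j),\qquad\na^\perp=(-\p_2,\p_1).
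\]
This field is bounded and divergence free. For $2\le r\le\varrho/2$, \eqref{loc} gives $|H|^2=r^{-2}+2\Re T_j+O^1(\hbar/r+rR^{-3})$. Therefore
\begin{align*}
\big(\rho^2-f(r)^2\big)\na\theta+(\rho^2-1)\na(d_j\va-\theta)
&=-2\Re T_j\,\na\theta-\frac1{2r^2}\na\Im(\lambda_jz^2)+O^1(R^{-2}r^{-2}+R^{-3})\\
&=-\tfrac32\na\Im T_j-\tfrac12\na^\perp\Re T_j+O^1(R^{-2}r^{-2}+R^{-3}).
\end{align*}
Since $(\rho^2-1)\na\alpha=O^1(R^{-2}r^{-3})$, we get $Y=O^1(R^{-2}r^{-2}+R^{-3})$ in this range. Directly from \eqref{loc} and \eqref{Hb}, $Y=O^1(R^{-2})$ for $r\le2$ and $Y=O^1(r^{-3})$ for $r\ge\varrho/2$. Item 2 follows.
\end{proof}

\subsection{The term of order $R^{-4}\log R$ in the energy}

\begin{proposition}\label{en}
There is a number $C_\ve=\pi N|\log\ve|+O(1)$, independent of $p$, such that
\[
E(V)=C_\ve+\cW(z(p))-\frac{9\pi}2\log R\sum_j|\lambda_j|^2+O^1\big(R^{-4}\sqrt{\log R}\big).
\]
\end{proposition}

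\begin{proof}
By Lemma \ref{res},
\[
E(V)=E(U)+\int_GY\cdot\na\alpha-\frac12\int_G\rho^2|\na\alpha|^2 .
\]
The middle term is $O^1(R^{-4}\sqrt{\log R})$, and $\int\rho^2|\na\alpha|^2=9\pi\log R\sum|\lambda_j|^2+O^1(R^{-4})$. It remains to show that $E(U)=C_\ve+\cW+O^1(R^{-4}\sqrt{\log R})$. The modification in the collar changes $E(U)$ by $O^1(\ve^3)$, so we ignore it. The energy density of $U$ is then
\begin{equation}\label{dens}
\frac12|\na\rho|^2+\frac12|H|^2-\frac14|H|^4+\Theta(|\xi|),\qquad\Theta(s)=\frac14\big(1-f(s)^2-s^{-2}\big)^2 ,
\end{equation}
with $\Theta(s)=O(s^{-8})$ at infinity.

Let $G_t=\{|\xi|>t\}$. As $t\to0$, the integral over $G_t$ of each term of \eqref{dens} has the form $At^{-2}+B\log t+C+o(1)$. We call $C$ its finite part. Then $E(U)$ is the sum of the four finite parts. That of the second term is $\cW(z(p))+\pi N|\log\ve|$, by definition.

\emph{The first term.} Let $k(t)=\int_{1/t}^\infty f'(s)^2s\,ds$, which is $O(t^4)$ near $0$. The $2$-form $|\na\rho|^2dx$ is the differential of $k(|H|)\,d\arg H$. By Stokes' formula and \eqref{Hb},
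\[
\int_G|\na\rho|^2=2\pi Nk(\infty)+O^1(\ve^4).
\]

\emph{The third term.} This is a quantitative form of the cancellation found in \cite{esp,kur}. Write
\[
H^2=\Lambda'+\Upsilon,\qquad\Upsilon=\sum_j\frac{2h_j}{x-b_j},\qquad\Lambda=-\sum_j\frac1{x-b_j}+\Lambda_0,
\]
where $\Lambda_0$ is holomorphic in $G$ and vanishes at a fixed point. The maximum principle gives $\Lambda_0'=O^1(\ve^2+\ve\hbar)$, so $\Lambda_0=O^1(\ve+\hbar)$. In the coordinate $\xi$ near $b_j$,
\[
\Lambda=-d_j/\xi+\Lambda_j+O(\xi),\quad\Lambda_j=O^1(1/R),\qquad\Upsilon\,dx=\big(2h_j/\xi+O(1)\big)\,d\xi .
\]
Apply Stokes' formula on $G_t$ to the forms $\Lambda\,\overline{d\Lambda}$ and $\Lambda\,\overline{\Upsilon dx}$. The integrals over $\p G$ are $O^1((\ve+\hbar)^2)=O^1(R^{-4})$. On the circles $|\xi|=t$, distinct powers of $\xi$ are orthogonal. Hence the $j$-th circle contributes $\pi t^{-2}+o(1)$ to $\int|\Lambda'|^2$, and a fixed multiple of $\Lambda_j\bar h_j$, plus $o(1)$, to $\int\Lambda'\overline\Upsilon$. The finite part of $\int|\Upsilon|^2$ is a Hermitian form in the $h_j$ with coefficients $O^1(\log R)$. Altogether, the finite part of $\int|H|^4$ is
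\[
O^1\big(R^{-4}+\hbar/R+\hbar^2\log R\big)=O^1\big(R^{-4}\sqrt{\log R}\big).
\]

\emph{The fourth term.} By \eqref{Hb}, $\int(1-\chi(|\xi|/\varrho))\Theta(|\xi|)=O^1(R^{-6})$. The set $\{|\xi|<\varrho\}$ consists of $N$ topological discs, on which
\[
x=b_j+\sum_{q\ge1}k_{j,q}\xi^q,\qquad k_{j,1}=d_j,\quad k_{j,2}=h_j,\quad k_{j,q}=O^1\big((2\varrho)^{1-q}\big)\text{ uniformly in }q.
\]
By Parseval's formula, the rest of the fourth term is the finite part of
\[
2\pi\sum_j\sum_{q\ge1}q^2|k_{j,q}|^2\int_t^\varrho\chi(s/\varrho)\,\Theta(s)\,s^{2q-1}\,ds .
\]
The terms with $q=1$ give a bounded number independent of $p$. Those with $q=2$ and $q=3$ give $O^1(\hbar^2)$ and $O^1(R^{-4})$. Those with $q\ge4$ add up to $O^1(R^{-6}\log R)$.
\end{proof}

Passing from $\O$ to $G$ multiplies $\lambda_j$ by $\ve^2$, and $\ve^4\log R=\delta^{4J+3}$ by \eqref{scales}. Propositions \ref{hier} and \ref{en} therefore give
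\begin{equation}\label{grad}
\delta^{-3}\,\na_pE(V)\to\na\mathcal F\quad\text{uniformly on }\cB .
\end{equation}

\subsection{The linearized problem}

Let $Lv=-\Delta v-(1-\rho^2)v+2(V,v)V$. We split each $v\in H^1_0(G;\C)$ as
\[
v=\im V\beta+w,\qquad\text{where }\beta\in H_0^1(G;\R)\text{ solves }-\Delta\beta+\rho^2\beta=(\im V,v).
\]
Thus $-\Delta\beta=(\im V,w)$. We use the norms
\[
\|v\|^2=\int_G\big[|\na\beta|^2+|\na w|^2+2|w|^2\big],\qquad
\|h\|_*=\|h\|_2+\sup_{\|v\|\le1}\int_G(h,v).
\]
The inequality $\|D^2\beta\|_2\le C\|\Delta\beta\|_2$ on $H^2\cap H^1_0$ is invariant under dilations, so $\|D^2\beta\|_2\le C\|v\|$. Combine this with $\|\beta\|_q\le Cq|G|^{1/q}\|\na\beta\|_2$ for $q=\log R$, and with the Sobolev embedding at unit scale. We obtain
\begin{equation}\label{log}
\|\beta\|_\infty\le C\log R\,\|v\|,\qquad\|h\|_*\le C\|h\|_2+C\log R\,\|h\|_1 .
\end{equation}
Since $\int(E'(V),v)=\int Y\cdot\na\beta+\int(E'(V),w)$, Lemma \ref{res} gives
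\begin{equation}\label{small}
\|E'(V)\|_*\le CR^{-2}.
\end{equation}
We also note the identity
\begin{equation}\label{Lv}
Lv=Lw-2\im\na\beta\cdot\na V-\im V\Delta\beta+\im\beta E'(V).
\end{equation}
Let $Z_{jl}=\chi(|x-b_j|)\,\p_lV$ for $l=1,2$. Let $\mathcal H$ be the space of all $v\in H_0^1$ such that $\int(v,Z_{jl})=0$ for every $j,l$.

\begin{lemma}\label{lin}
For small $\ve$ and every $h\in L^2$, there are unique $v\in\mathcal H$ and $c\in\R^{2N}$ such that $Lv=h+\sum c_{jl}Z_{jl}$. Moreover, $\|\na\beta\|_{H^1}+\|w\|_{H^2}\le C\|h\|_*$.
\end{lemma}

\begin{proof}
We claim that $\int(Lv,v)\ge C^{-1}\|v\|^2$ on $\mathcal H$. The second derivative of $E(e^{\im t\beta}(V+tw))$ at $t=0$ is
\[
\mathcal A(\beta,w)=\int(Lw,w)+\int\Big[\rho^2|\na\beta|^2+2\na\beta\cdot\big((\im V,\na w)+(\im w,\na V)\big)\Big].
\]
It differs from $\int(Lv,v)$ by $\int(E'(V),2\im\beta w-\beta^2V)$, which is $o(1)\|v\|^2$ by Lemma \ref{res} and \eqref{log}. Integrating by parts and using $-\Delta\beta=(\im V,w)$, we find
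\begin{equation}\label{AK}
\mathcal A=\|v\|^2+\mathcal K,\qquad
\mathcal K=\int\Big[4\na\beta\cdot(\im w,\na V)-(1-\rho^2)\big(|\na\beta|^2+3|w|^2\big)\Big].
\end{equation}

Suppose that, along a sequence $\ve\to0$, there are $v\in\mathcal H$ with $\|v\|=1$ and $\limsup\mathcal A\le0$. Translate $b_j$ to the origin and subtract from $\beta$ its mean on the unit disc. Along a subsequence we obtain limits $(\beta_j,w_j)$ on $\R^2$, with $\na\beta_j\in L^2$ and $w_j\in H^1$. After a change of phase and possibly a conjugation, $V$ tends to $V_0$, and $-\Delta\beta_j=(\im V_0,w_j)$.

The convergence of $\na\beta$ and $w$ is strong in $L^2_{\rm loc}$, and the coefficients of $\mathcal K$ are $O(1/(1+r))$. Hence $\mathcal K$ tends to the sum of the corresponding expressions $\mathcal K_j$ for the limits, and $1+\sum\mathcal K_j\le0$. So the pairs $(\na\beta_j,w_j)$ do not all vanish. By \eqref{AK} and lower semicontinuity, $\sum_j\mathcal A_0(\beta_j,w_j)\le0$, where $\mathcal A_0$ is the form $\mathcal A$ associated with $V_0$.

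On test functions, $\mathcal A_0(\beta,w)$ is the quadratic form of $L_0$ at $\im V_0\beta+w$. By density, $\mathcal A_0\ge0$ whenever $\na\beta\in L^2$ and $w\in H^1$. Each $(\beta_j,w_j)$ is thus a null vector of a nonnegative form, and $v_j=\im V_0\beta_j+w_j$ solves $L_0v_j=0$.

The angular mean of $(\im e^{\im\theta},v_j)$ is bounded near $0$ and solves $y''+y'/r-y/r^2+(1-f^2)y=0$. It therefore equals $\gamma_jf$ for a constant $\gamma_j$. Let $\bar\beta_j$ be the angular mean of $\beta_j$. Then $v_j-\im\gamma_jV_0$ is the sum of $\im V_0(\beta_j-\bar\beta_j)$ and of a map in $H^1$. It satisfies \eqref{space}, because $\int|\beta_j-\bar\beta_j|^2/r^2\le\int|\na\beta_j|^2$. Hence it is a combination of $\p_1V_0$ and $\p_2V_0$.

The orthogonality conditions pass to the limit, since $\int(\im V,Z_{jl})=O(R^{-2})$ and the subtracted means are $O(\log R)$. They force this combination to vanish. Thus $w_j=\im V_0(\gamma_j-\beta_j)$. It follows that $\beta_j-\gamma_j\in H^1(\R^2)$ and $\Delta(\beta_j-\gamma_j)=f^2(\beta_j-\gamma_j)$. So $\beta_j=\gamma_j$ and $w_j=0$ for every $j$. This contradiction proves the claim.

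The Lax-Milgram lemma now gives $v$ and $c$, with $\|v\|\le C\|h\|_*$. Testing the equation with the $Z_{jl}$ and using \eqref{Lv}, we get $|c|\le C\|h\|_*$. Then \eqref{Lv} gives $\|\Delta w\|_2\le C\|h\|_*$, which completes the estimate.
\end{proof}

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem \ref{real}]
\emph{Step 1. Reduction to finitely many equations.} We look for $u=e^{\im\beta}(V+w)$, with $v=\im V\beta+w\in\mathcal H\cap H^2$. By \eqref{Lv},
\[
e^{-\im\beta}E'(u)=E'(V)+Lv-\im\beta E'(V)+\mathcal N(v),
\]
where
\[
\mathcal N(v)=-2\im\na\beta\cdot\na w-\im w\Delta\beta+\big(|\na\beta|^2+|w|^2\big)(V+w)+2(V,w)w .
\]
We use the norm $\|v\|'=\|\na\beta\|_{H^1}+\|w\|_{H^2}$. The terms of $\mathcal N$ come from uniformly bounded bilinear or trilinear maps into $L^1\cap L^2$. So, by \eqref{log} and Lemma \ref{res}, on a ball $\{\|v\|'\le C_1R^{-2}\}$ the map $v\mapsto\mathcal N(v)-\im\beta E'(V)$ has Lipschitz constant $O(R^{-2}\log^3R)$ from $\|\cdot\|'$ to $\|\cdot\|_*$. Lemma \ref{lin}, estimate \eqref{small} and the contraction principle give $v$ and $c$, continuous in $p\in\cB$, such that
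\begin{equation}\label{proj}
E'(u)=e^{\im\beta}\sum c_{jl}Z_{jl},\qquad\|v\|'\le CR^{-2}.
\end{equation}
It remains to find $p$ such that $c=0$.

\emph{Step 2. The multipliers.} Fix $p$ and a unit vector $\dot p$. For small real $\tau$, let $V_\tau$ be the approximate solution associated with $b+\tau\dot b$. Let $\beta_\tau$, $w_\tau$ be the compositions of $\beta$, $w$ with $(\mathrm{id}+\tau X)^{-1}$, and let $u_\tau=e^{\im\beta_\tau}(V_\tau+w_\tau)$. All the $u_\tau$ have the same boundary values. We compute the derivative of $E(u_\tau)$ at $\tau=0$ in two ways.

First, by Lemma \ref{res},
\begin{equation}\label{exp}
E(u_\tau)=E(V_\tau)+\int Y_\tau\cdot\na\beta_\tau+\int\big(E'(V_\tau),w_\tau\big)+\int\Pi_\tau .
\end{equation}
Here $\Pi_\tau$ is a polynomial in $(\na\beta_\tau,w_\tau,\na w_\tau)$ with terms of degrees $2$ to $4$, whose coefficients are polynomials in $V_\tau$ and $\na V_\tau$. Change variables by $\mathrm{id}+\tau X$ in the three integrals. This freezes $\beta$ and $w$, so the derivative falls only on $Y$, $E'(V)$, $V$, $\na V$, and on Jacobian factors controlled by $DX$. Lemma \ref{res} and \eqref{proj} then give
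\begin{equation}\label{one}
\frac d{d\tau}E(u_\tau)\Big|_{\tau=0}=\na_pE(V)\cdot\dot p+O(R^{-4}).
\end{equation}

Second, the same derivative equals $\sum c_{jl}\int(Z_{jl},e^{-\im\beta}\p_\tau u_\tau)$, by \eqref{proj}. On $B(b_j,1)$ we have
\[
\p_\tau u_\tau\big|_{\tau=0}=-\dot b_j\cdot\na u+e^{\im\beta}\dot V .
\]
On this disc $\dot V$ is a linear function of $\dot b$. It satisfies $|\dot V|\le C|\dot b|/R$, because the other vortices and the boundary are at distance at least $cR$. Therefore
\begin{equation}\label{two}
\frac d{d\tau}E(u_\tau)\Big|_{\tau=0}=c\cdot M\dot b,\qquad M=-\Big(\int_{\R^2}\chi(|x|)\,|\p_1V_0|^2\Big)I+o(1),
\end{equation}
where the matrix $M$ depends continuously on $p$.

\emph{Step 3. Conclusion.} Set $\mathcal V(p)=(M\,\p b/\p p)^Tc$. We have $R^{-4}=o(\delta^3)$. So \eqref{one}, \eqref{two} and \eqref{grad} show that $\delta^{-3}\mathcal V\to\na\mathcal F$ uniformly on $\cB$. Since $\na\mathcal F$ has a nondegenerate zero at the center of $\cB$, the Brouwer degree provides a zero of $\mathcal V$ for every small $\ve$. The matrices $M$ and $\p b/\p p$ are invertible, so $c=0$ at this point. Thus $u_\ve(x)=u(x/\ve)$ solves \eqref{EL}.

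By \eqref{log} and \eqref{proj}, $\|u-U\|_\infty\to0$. As the clusters collapse to the points $a_m$, we get $u_\ve\to u_*$ in $L^2(\O)$. Next, $\||u|^2-\rho^2\|_2\to0$, and $\int_G(1-\rho^2)^2\to2\pi N$ by dominated convergence. This gives the limit of the potential energy. Finally, \eqref{exp}, Proposition \ref{en} and \eqref{lim} give $E(u)=\pi N|\log\ve|+O(1)$.
\end{proof}

\subsection{Loss of compactness}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\O$ and $(a_j,d_j)_{1\le j\le8}$ be given by Proposition \ref{seed}. Write $|d_j|=(2/3)^{q_j}$ and $q=\max q_j$. For $J>q$, put $n=2^{J-q}3^q$. Then
\[
n|d_j|=2^{J-q+q_j}\,3^{q-q_j}
\]
is a product of exactly $J$ factors from $\{2,3\}$, at least one of which is $2$.

For $a'$ close to $a=(a_1,\dots,a_8)$, let $H_0(\cdot\,;a')$ be the function $H$ associated with $(a_j',d_j)$ and the boundary datum $1$. It has a simple zero $a_0(a')$, depending smoothly on $a'$.

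Let $g$ have degree $d$. Consider the points $a_j'$ with weights $nd_j$, together with $|d|$ points $a_0(a')+n^{-1/2}x_l$ of weight $\sgn d$. The function $H$ of this configuration is $nH_0+H_1$, where $H_1$ is associated with the last $|d|$ points and with $g$. As $n\to\infty$, the equilibrium equations, suitably normalized, converge in $C^1$ to the equations of Proposition \ref{seed} for $a'$, together with
\[
H_0'(a_0(a');a')\,x_l+\sgn d\sum_{m\ne l}\frac1{x_l-x_m}=0,\qquad l=1,\dots,|d| .
\]
A complex dilation reduces the latter system to $x_l=\sum_{m\ne l}(x_l-x_m)^{-1}$. This has a nondegenerate solution: the maximum point of $\sum_{l<m}\log(x_m-x_l)-\frac12\sum x_l^2$ over real $x_1<\dots<x_{|d|}$, at which the Hessian is negative definite.

Hence, for every large $J$, there is a nondegenerate equilibrium for the datum $g$. At its first eight points the coefficients $\kappa_j$ are close to those of Proposition \ref{seed}, so they are nonzero. This equilibrium is therefore $J$-admissible. Let $u_*^J$ be its canonical harmonic map, and let $u_\ve^J$ be the solutions given by Theorem \ref{real}. Their number of vortices, $N_J=n^2\sum d_j^2+|d|$, tends to infinity with $J$.

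Away from finitely many points, $H/n$ converges locally uniformly to $H_0(\cdot\,;a)$, whose zeros are isolated. One integration by parts gives $\int_\O\phi\,u_*^J=O(1/n)$ for each test function $\phi$ supported away from the zeros and poles of $H_0(\cdot\,;a)$. Since $|u_*^J|=1$, it follows that $u_*^J\rightharpoonup0$ in $L^2(\O)$.

Choose $\ve_J\downarrow0$ such that, for all $\ve\le\ve_J$, the solution $u_\ve^J$ exists and satisfies
\[
\|u^J_\ve-u_*^J\|_2\le\frac1J,\qquad\frac1{\ve^2}\int_\O W(u_\ve^J)\ge N_J,\qquad E_\ve(u_\ve^J)\ge N_J|\log\ve| .
\]
The family defined by $u_\ve=u_\ve^J$ for $\ve_{J+1}<\ve\le\ve_J$ has the limits stated in items 1 and 2. Since $|u_\ve|\le1$ by the maximum principle, an a.e.\ convergent subsequence would converge strongly in $L^2$. Its limit would both vanish and have modulus one, which is impossible.
\end{proof}

\end{document}
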